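# Increasing paths in edge-ordered complete graphs: a sublinear upper bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chvátal and Komlós asked in 1971 how long an increasing path must exist when the edges of $K_n$ are linearly ordered. We show that the answer is not linear in $n$: there is an ordering in which every increasing path has at most $(16+o(1))n/\log_2 n$ edges. When $n$ is a power of two, our ordering lists the perfect matchings of a 1-factorisation one after another. We also prove that every ordering of this kind contains an increasing path with $\Omega(n/\log^2 n)$ edges.

## 1 Introduction

An *edge-ordering* of a graph is a linear order on its edges. A path or a trail is *increasing* if its edges are traversed in this order. Let $f(n)$ be the largest number such that every edge-ordering of $K_n$ contains an increasing path with $f(n)$ edges. This paper concerns the following problem.

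**Problem 1.1** (Chvátal–Komlós 1971 [CK71])**.** *How fast does $f(n)$ grow?*

Graham and Kleitman [GK73] showed that there is always an increasing *trail* with $n-1$ edges, and that $(1-o(1))\sqrt n\le f(n)\le 3n/4$. Milans [Mil17] raised the lower bound to $\Omega((n/\log n)^{2/3})$. Bucić, Kwan, Pokrovskiy, Sudakov, Tran and Wagner [BKP+20] raised it further to $n/2^{O(\sqrt{\log n\log\log n})}$. Martinsson [Mar19] proved that a random ordering has, with high probability, an increasing Hamilton path. To our knowledge, the best upper bound so far is $f(n)\le(\frac12+o(1))n$, obtained by Calderbank, Chung and Sturtevant [CCS84] in 1984.

These results leave open whether $f(n)$ is linear in $n$. We show that it is not. All logarithms are to base 2.

**Theorem 1.2** (Main result)**.** *For every $\varepsilon>0$ there is a number $n_0$ such that for each $n>n_0$ the graph $K_n$ has an edge-ordering in which every increasing path has at most $(16+\varepsilon)n/\log n$ edges. If $n$ is a power of two, the ordering can be chosen to list the perfect matchings of a 1-factorisation one after another.*

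For orderings of the latter kind, the bound is best possible up to a factor $O(\log n)$.

**Theorem 1.3.** *Let $d\ge2$ and $\alpha\in(0,1]$. Suppose that $G$ has average degree at least $\alpha d$, and that its edges are ordered by listing $d$ matchings one after another. Then $G$ contains an increasing path with at least*
$$\frac{\alpha^4d}{2\cdot10^5\log^2d}$$
*edges.*

We do not improve the lower bound of [BKP+20] for arbitrary orderings.

Our method loosely resembles, and borrows terminology from, the tree-embedding scheme of Hladký, Komlós, Piguet, Simonovits, Stein and Szemerédi [HKP+17]. There, part of the host graph is covered by edge-disjoint *dense spots*, and the tree is cut at few vertices into small *shrubs* (a *fine partition*). The shrubs are embedded one by one. Success depends on how the set $U$ of used vertices meets the place intended for the next shrub, and two devices control this. By the *avoiding property*, all but few candidate vertices lead to a spot that $U$ barely meets. Random choices control the share of $U$ in each of a limited number of test sets.

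For Theorem 1.2 we construct an obstruction. In Section 3 we build an ordering from dense spots so that every increasing path has a fine partition whose shrubs lie in single spots. As the shrubs are few, so are the possible sequences of spots. In Section 4 we place the spots at random. Along every possible sequence, the earlier spots then take their proportional share of the later ones, so the path cannot avoid them. The recursion is in the spirit of the ordering in [CCS84], which sorts the edges by the sum of their ends in $\mathbb Z_2^r$. The gain comes from the random placement.

In Section 5 we prove an avoiding property for orderings by matchings. For this we use the heights introduced in [Mil17]. Both theorems are proved in Section 6. No result of [HKP+17] is needed as a black box.

## 2 Notation and preliminaries

### 2.1 General notation

We write $[n]=\{1,\dots,n\}$. Graphs are finite and simple, and $e(G)$ is the number of edges of $G$. A path may consist of a single vertex. A set of vertices *covers* a trail if it contains an end of each edge of the trail. A path covered by $c$ vertices has at most $2c$ edges.

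### 2.2 Schedules

A *schedule* of a graph is a partition of its edges into a sequence of matchings $M_1,\dots,M_d$, called *rounds*. Empty rounds are allowed. A trail in a scheduled graph is *increasing* if the indices of the rounds strictly increase along it.

Consecutive edges of a trail never lie in the same matching. Hence any edge-ordering that lists $M_1,\dots,M_d$ one after another has exactly the same increasing trails as the schedule. We can therefore work with schedules throughout.

### 2.3 Two facts

The first fact is Hoeffding's bound for sampling without replacement [Hoe63].

**Fact 2.1.** *Let $X$ and $Y$ be independent, uniformly random subsets of prescribed sizes of an $m$-element set. Then for each $\delta>0$,*
$$\mathbf P\left[\,|X\cap Y|<\frac{|X||Y|}{m}-\delta m\right]\le\exp(-2\delta^2m).$$

Set $\sigma_i:=2/(i+2)$ for $i\ge0$. The second fact is the usual estimate for the survival probability of a critical binary branching process, with an error term added.

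**Fact 2.2.** *Let $i\ge1$ and $\eta\ge0$. If $x,y\in[0,1]$ are both at most $\sigma_{i-1}+\eta$, then $\frac12(x+y-xy)\le\sigma_i+\eta$.*

*Proof.* Let $\psi(z):=z-z^2/2$ and $z_0:=\min\{1,\sigma_{i-1}+\eta\}$. The expression $x+y-xy$ is non-decreasing in each variable on $[0,1]^2$, and $0\le\psi'\le1$ on $[0,1]$. Thus
$$\tfrac12(x+y-xy)\le\psi(z_0)\le\psi(\sigma_{i-1})+\eta=\frac{2i}{(i+1)^2}+\eta\le\sigma_i+\eta.\qquad\square$$

## 3 Dense spots and fine partitions

In this section we describe a family of schedules of complete bipartite graphs and show how they cut increasing trails into pieces. Fix $s\in\mathbb N$ and set $m_j:=2^js$.

**Definition 3.1 (tower).** A *tower with spot size $s$* is a sequence $\Gamma_0,\Gamma_1,\dots$. Each $\Gamma_j$ is a copy of $K_{m_j,m_j}$ with an *$A$-side*, a *$B$-side*, and a schedule consisting of $m_j$ perfect matchings. The schedule of $\Gamma_0$ is arbitrary, and $\Gamma_{j+1}$ arises from $\Gamma_j$ as follows.

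(a) The sides of $\Gamma_{j+1}$ are $A^1\cup A^2$ and $B^1\cup B^2$, where $A^1,A^2,B^1,B^2$ are disjoint sets of size $m_j$, called *halves*.

(b) For each $(x,y)\in[2]^2$ we choose a bijection from the $A$-side of $\Gamma_j$ to $A^x$, and a bijection from its $B$-side to $B^y$. The resulting copy of $\Gamma_j$ is a *block*. It is *early* if $x=y$, and *late* otherwise.

(c) For $t\in[m_j]$, round $t$ of $\Gamma_{j+1}$ is the union of the $t$-th rounds of the two early blocks. Round $m_j+t$ is the union of the $t$-th rounds of the two late blocks.

The only *spot* of $\Gamma_0$ is $\Gamma_0$ itself. The *spots* of $\Gamma_{j+1}$ are the spots of its four blocks.

So the spots of $\Gamma_j$ are copies of $K_{s,s}$ that partition its edges. The two early blocks are vertex-disjoint, and so are the two late blocks. Each half lies in one early and one late block. Most importantly, *any early block and any late block have exactly one half in common*.

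**Definition 3.2 (route, rank).** A *route* in $\Gamma_j$ is a sequence of $2^j$ spots, each equipped with an *$A$-rank* and a *$B$-rank*. The only route in $\Gamma_0$ consists of its spot, with both ranks equal to $0$.

A route in $\Gamma_{j+1}$ is obtained by choosing an early block and a late block, and concatenating a route in the former with a route in the latter. If the common half of the two blocks lies in the $A$-side, we increase the $A$-ranks of all these spots by one. Otherwise we increase their $B$-ranks by one.

Note that the ranks of a spot depend on the route.

**Fact 3.3.** *There are $4^{2^j-1}$ routes in $\Gamma_j$. In each of them, the two ranks of every spot sum to $j$.*

*Proof.* The number $r_j$ of routes satisfies $r_0=1$ and $r_{j+1}=4r_j^2$. Each step of Definition 3.2 increases exactly one rank of every spot. $\square$

The next lemma provides the fine partition. The subtrails $P_t$ play the role of the shrubs.

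**Lemma 3.4.** *Let $P$ be an increasing trail in $\Gamma_j$. Then there are a route $(S_1,\dots,S_{2^j})$ and a partition of $P$ into consecutive subtrails $P_1,\dots,P_{2^j}$, some possibly without edges, such that $E(P_t)\subseteq E(S_t)$ for each $t$.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Let $P$ be an increasing trail in $\Gamma_{j+1}$. By Definition 3.1(c), the edges of $P$ in early blocks form an initial subtrail $P'$, and the remaining edges form a final subtrail $P''$.

The early blocks are vertex-disjoint and $P'$ is connected, so all edges of $P'$ lie in one early block. Likewise, all edges of $P''$ lie in one late block. If one of these subtrails has no edges, choose its block arbitrarily. Both subtrails are increasing in their blocks. Apply the induction hypothesis to each, and concatenate the two routes. $\square$

## 4 Placing the dense spots

### 4.1 Overview

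A route in $\Gamma_j$ has $2^j$ spots with $s$ vertices on each side. If these spots were nearly disjoint, they could fill $\Gamma_j$. We choose the bijections in Definition 3.1 so that no route comes close to this.

Consider a half shared by an early and a late block. Suppose that the routes in these two blocks each occupy a proportion $x$ of the half. With independent random bijections they overlap in a proportion of about $x^2$. So they occupy a proportion of about $x-x^2/2$ of the whole side. After $i$ such steps the proportion is down to about $2/i$.

Two points need care. First, the overlap must occur for all routes simultaneously. By Fact 3.3 there are only $\exp(O(m_j/s))$ routes, so a union bound works when $s$ is large. Second, each step gains on one side only, and the route decides which. This is the purpose of the ranks: we shall charge each spot to the side on which it has gained more often.

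### 4.2 Overlaps along all routes

For a route $R$ in $\Gamma_j$ and $i\ge0$, let $A_i(R)$ be the set of vertices in the $A$-side that lie in a spot of $R$ with $A$-rank at least $i$. Define $B_i(R)$ analogously. Both sets are empty when $i>j$.

**Lemma 4.1.** *Let $s\in\mathbb N$ and $\delta:=\sqrt{2/s}$. There is a tower with spot size $s$ such that for all $i,j\ge0$ and every route $R$ in $\Gamma_j$,*
$$\max\{|A_i(R)|,|B_i(R)|\}\le(\sigma_i+j\delta)\,m_j.\tag{4.1}$$

*Proof.* Since $\sigma_0=1$, inequality (4.1) holds whenever $i=0$. It also holds whenever $i>j$. In particular, it holds for $\Gamma_0$. Suppose that $\Gamma_j$ has been fixed and satisfies (4.1). Choose the eight bijections defining $\Gamma_{j+1}$ uniformly and independently at random.

Consider a half $A^x$. Let $\pi'$ and $\pi''$ be the bijections onto $A^x$ that belong to its early and its late block. For routes $R',R''$ in $\Gamma_j$ and $0\le i\le j$, we ask that
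$$\big|\pi'(A_i(R'))\cap\pi''(A_i(R''))\big|\ge\frac{|A_i(R')|\,|A_i(R'')|}{m_j}-\delta m_j.\tag{4.2}$$
We make the analogous requirements for the halves $B^y$ and the sets $B_i$.

By Fact 2.1, each requirement fails with probability at most $\exp(-2\delta^2m_j)=\exp(-4\cdot2^j)$. By Fact 3.3, the number of requirements is
$$4(j+1)\,16^{2^j-1}\le\tfrac14\cdot32^{2^j}.$$
As $32<e^4$, we can fix bijections that meet all of them.

Now let $R$ be a route in $\Gamma_{j+1}$, formed from copies of the routes $R'$ and $R''$ of $\Gamma_j$. Let $1\le i\le j+1$. By symmetry it suffices to bound $|A_i(R)|$.

*Case I: the common half of the two blocks lies in the $B$-side.* The $A$-ranks are unchanged, so $A_i(R)$ is the union of a copy of $A_i(R')$ and a copy of $A_i(R'')$. Therefore
$$|A_i(R)|\le2(\sigma_i+j\delta)m_j=(\sigma_i+j\delta)m_{j+1}.$$

*Case II: the common half lies in the $A$-side.* All $A$-ranks have increased by one. With $\pi',\pi''$ as above for this half,
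$$A_i(R)=\pi'(A_{i-1}(R'))\cup\pi''(A_{i-1}(R'')).$$
Set $a':=|A_{i-1}(R')|/m_j$ and $a'':=|A_{i-1}(R'')|/m_j$. Both numbers lie in $[0,1]$, and both are at most $\sigma_{i-1}+j\delta$ by (4.1). Using (4.2) and then Fact 2.2, we get
$$\frac{|A_i(R)|}{m_{j+1}}\le\frac{a'+a''-a'a''+\delta}{2}\le\sigma_i+(j+1)\delta.$$

Thus $\Gamma_{j+1}$ satisfies (4.1). $\square$

**Lemma 4.2.** *For all $s,L\in\mathbb N$, the graph $K_{m_L,m_L}$ has a schedule of $m_L$ perfect matchings in which every increasing trail is covered by at most*
$$\left(\frac{8}{L+4}+2L\sqrt{\frac2s}\right)m_L$$
*vertices.*

*Proof.* Take $\Gamma_L$ from the tower of Lemma 4.1, and let $P$ be an increasing trail in it. Let $R$ be the route given by Lemma 3.4, and set $i:=\lceil L/2\rceil$.

By Fact 3.3, every spot of $R$ has $A$-rank or $B$-rank at least $i$. So one of its two sides is contained in $A_i(R)\cup B_i(R)$. As every edge of $P$ lies in a spot of $R$, this set covers $P$. The bound follows from (4.1) and $\sigma_i\le4/(L+4)$. $\square$

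## 5 Embedding paths in scheduled graphs

### 5.1 Overview

We now prepare the proof of Theorem 1.3. To find a path in an interval of rounds, we cut the interval in two and find a path $P_1$ in the first part. We then wait at the end of $P_1$ until many candidates for the next vertex have appeared. We pick a candidate that suffers little from the deletion of $V(P_1)$, and continue in the second part.

The prospects of a vertex are measured by its *height*. This is the number of filled cells in its column of the height table of [Mil17], except that we allow arbitrary initial values. Deleting a first path and bounding the resulting drop in height is also the strategy of [Mil17] and [BKP+20]. The additional point here is that a schedule lets us confine the deletion to a short interval, in which every vertex has few edges. Each doubling of the interval then costs only a small fraction of its length.

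### 5.2 Heights and the avoiding property

Let $H$ be a scheduled graph on a vertex set $V$, and fix a linear order on $V$. An *interval* is a possibly empty set of consecutive rounds.

**Definition 5.1 (height).** Let $I$ be an interval and let $g:V\to\mathbb Z$. Start with the values $g$, and go through the rounds of $I$ from the last to the first. Each edge of the current round *raises* by one the value of whichever of its ends currently has the smaller value. Ties go to the end that comes first in $V$. The resulting function is denoted by $h^H_I[g]$, or by $h_I[g]$ if $H$ is clear.

**Fact 5.2.** *The following statements hold.*

*(i) We have $g\le h_I[g]\le g+|I|$. The sum of $h_I[g]-g$ over $V$ is the number of edges in the rounds of $I$.*

*(ii) If $I$ consists of $I_1$ followed by $I_2$, then $h_I[g]=h_{I_1}[h_{I_2}[g]]$.*

*(iii) If an edge $vu$ raises $v$ during the computation of $h_I[g]$, then $g(u)\ge h_I[g](v)-2|I|$.*

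*(iv) If $H'$ is a spanning subgraph of $H$ with the inherited schedule, then $h^{H'}_I[g]\le h^H_I[g]$.*

*Proof.* Statements (i) and (ii) follow from the definition, since each round is a matching.

For (iii), consider the moment just before $vu$ raises $v$. The value of $u$ is at most $g(u)+|I|$. It is also at least the value of $v$, which is at least $g(v)\ge h_I[g](v)-|I|$.

For (iv), let $a'\le a$ be the current values for $H'$ and $H$ before some round. If $a'(v)<a(v)$, the inequality at $v$ survives the round, since the values are integers. Suppose that $a'(v)=a(v)$ and that $vu$ raises $v$ in $H'$. As $a(u)\ge a'(u)$ and ties are broken in the same way, $vu$ raises $v$ in $H$ too. $\square$

For $U\subseteq V$, let $H_U$ be obtained from $H$ by deleting all edges that meet $U$. The next lemma is our avoiding property.

**Lemma 5.3.** *Let $I$ be an interval, let $g:V\to\mathbb Z$, and let $U,X\subseteq V$ with $X\ne\emptyset$. Then some $y\in X$ satisfies*
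$$h^{H_U}_I[g](y)\ge h^H_I[g](y)-\frac{|U||I|}{|X|}.$$

*Proof.* By Fact 5.2(iv), the function $h^H_I[g]-h^{H_U}_I[g]$ is non-negative. By Fact 5.2(i), its sum is the number of edges in the rounds of $I$ that meet $U$. This number is at most $|U||I|$. Now average over $X$. $\square$

### 5.3 The main embedding lemma

**Lemma 5.4.** *Let $p,q\in\mathbb N$, and set $\ell_j:=2^j\cdot8pq^2$ for $j\ge0$. Let $H$ be a scheduled graph on $V$, let $I$ be an interval with $|I|\le\ell_j$, let $g:V\to\mathbb Z$, and let $v\in V$. Then $H$ contains an increasing path $P$ from $v$ to some vertex $w$, using only rounds of $I$, such that*

*(a) $e(P)<2^{j+1}$, and*

*(b) $2\ell_0\,e(P)+g(w)\ge h_I[g](v)-\dfrac{|I|}{p}-\dfrac{j\ell_j}{q}$.*

*Proof.* We use induction on $j$. Let $j=0$. If no edge raises $v$, take the path consisting of $v$ alone. Otherwise take an edge that raises $v$. It satisfies (b) by Fact 5.2(iii).

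Assume the lemma for $j$, write $\ell:=\ell_j$, and let $|I|\le2\ell$. Split $I$ into an interval $I_1$ followed by an interval $I_2$, each with at most $\ell$ rounds. Set $h_1:=h_{I_2}[g]$. Apply the induction hypothesis to $I_1$, $h_1$ and $v$. By Fact 5.2(ii), we obtain a path $P_1$ from $v$ to a vertex $z$ with
$$2\ell_0\,e(P_1)+h_1(z)\ge h_I[g](v)-\frac{|I_1|}{p}-\frac{j\ell}{q}.\tag{5.1}$$
The set $U:=V(P_1)$ satisfies
$$|U|\le2^{j+1}=\frac{\ell}{4pq^2}.\tag{5.2}$$

Let $t:=\ell/(2q)$, which is an integer. Cut $I_2$ into consecutive *windows* of $t$ rounds, the last one possibly shorter. Call a window *busy* if its edges raise $z$ at least $t/p$ times during the computation of $h_1$.

*Case I: no window is busy.* Then
$$h_1(z)-g(z)\le\left(\frac{|I_2|}{t}+1\right)\frac tp\le\frac{|I_2|}{p}+\frac\ell q.$$
By (5.1), the path $P:=P_1$ is as required.

*Case II: some window is busy.* Let $J$ be the earliest busy window. Let $I'$ and $I''$ be the parts of $I_2$ before and after $J$. Set
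$$h_2:=h_{J\cup I''}[g],\qquad h_3:=h_{I''}[g],\qquad h_3':=h^{H_U}_{I''}[g].$$
The interval $I'$ is a union of full windows, none of them busy. Hence
$$h_2(z)\ge h_1(z)-\frac{|I'|}{p}.\tag{5.3}$$

Let $X$ be the set of vertices $y\notin U$ such that $zy$ lies in a round of $J$ and raises $z$. Since $J$ is busy and $H$ is simple, (5.2) gives
$$|X|\ge\frac{\ell}{2pq}-|U|\ge\frac{\ell}{4pq}.$$
By Fact 5.2(iii), applied to $J$ and $h_3$, every $y\in X$ satisfies
$$h_3(y)\ge h_2(z)-2t=h_2(z)-\frac\ell q.\tag{5.4}$$
By Lemma 5.3 and (5.2), we can fix $y\in X$ with
$$h_3'(y)\ge h_3(y)-\frac{|U|\,\ell}{|X|}\ge h_3(y)-\frac\ell q.\tag{5.5}$$

Apply the induction hypothesis to $H_U$, $I''$, $g$ and $y$. We obtain a path $P_2$ from $y$ to a vertex $w$ with
$$2\ell_0\,e(P_2)+g(w)\ge h_3'(y)-\frac{|I''|}{p}-\frac{j\ell}{q}.\tag{5.6}$$
The vertices of $U$ are isolated in $H_U$, and $y\notin U$. So $P_2$ is disjoint from $P_1$.

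Let $P$ consist of $P_1$, the edge $zy$, and $P_2$. These three parts use rounds of $I_1$, $J$ and $I''$, respectively, so $P$ is an increasing path. It has at most $2(2^{j+1}-1)+1<2^{j+2}$ edges. Combining (5.1) and (5.3)–(5.6), we get
$$2\ell_0\,e(P)+g(w)\ge h_I[g](v)-\frac{|I|}{p}-\frac{(2j+2)\ell}{q}.$$
As $\ell_{j+1}=2\ell$, this is (b) for $j+1$. $\square$

## 6 Proofs of Theorems 1.2 and 1.3

### 6.1 Proof of Theorem 1.2

For a graph $G$, let $c(G)$ be the least number such that $G$ has a schedule in which every increasing trail is covered by at most $c(G)$ vertices. This parameter does not increase when we pass to a subgraph. By Sections 2.1 and 2.2, we have $f(n)\le2c(K_n)$.

We first treat complete bipartite graphs. Given a large number $m$, set
$$L:=\lfloor\log m-5\log\log m\rfloor\qquad\text{and}\qquad s:=\lceil m/2^L\rceil.$$
Then $s\ge\log^5m$, and $m\le2^Ls\le(1+\log^{-5}m)\,m$. Moreover, $L\sqrt{2/s}=O(\log^{-3/2}m)$. Thus Lemma 4.2 yields
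$$c(K_{m,m})\le(8+o(1))\frac{m}{\log m}.\tag{6.1}$$

Next, split the vertices of $K_n$ into two parts of size at most $\lceil n/2\rceil$. Schedule the edges between the parts first. After them, run schedules of the two parts in parallel. An increasing trail then consists of an increasing trail between the parts, followed by an increasing trail inside a single part. Hence
$$c(K_n)\le c\big(K_{\lceil n/2\rceil,\lceil n/2\rceil}\big)+c\big(K_{\lceil n/2\rceil}\big).\tag{6.2}$$

Set $n_i:=\lceil n/2^i\rceil$ and $r:=\lceil2\log\log n\rceil$. Uniformly for $i\le r$, we have $\log n_i=(1+o(1))\log n$. Apply (6.2) $r$ times, and use (6.1) together with the trivial bound $c(K_{n_r})\le n_r$. This gives
$$c(K_n)\le(8+o(1))\sum_{i=1}^r\frac{n_i}{\log n}+n_r\le(8+o(1))\frac{n}{\log n}.$$
The first assertion of the theorem follows.

Finally, let $n$ be a power of two. Then so is each $m=n_i$, and hence $2^Ls=m$. So Lemma 4.2 schedules each $K_{n_i,n_i}$ by perfect matchings. Use any 1-factorisation for the copies of $K_{n_r}$. Every round of the resulting schedule of $K_n$ is then a perfect matching. $\square$

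### 6.2 Proof of Theorem 1.3

Let $I$ be the interval of all $d$ rounds of $G$, and let $g$ be identically zero. By Fact 5.2(i), some vertex $v$ satisfies
$$h_I[g](v)\ge\frac{e(G)}{|V(G)|}\ge\frac{\alpha d}{2}.$$
Set $p:=\lceil8/\alpha\rceil$ and $q:=\lceil16(\log d)/\alpha\rceil$. Then $p\le9/\alpha$ and $q\le17(\log d)/\alpha$.

With $\ell_j$ as in Lemma 5.4, let $j$ be minimal such that $\ell_j\ge d$. Either $j=0$, or else $\ell_j<2d$ and $j\le\log d$. In both cases $j\ell_j\le2d\log d$. Lemma 5.4 therefore gives an increasing path $P$ with
$$2\ell_0\,e(P)\ge\frac{\alpha d}{2}-\frac dp-\frac{2d\log d}{q}\ge\frac{\alpha d}{4}.$$
Since $\ell_0=8pq^2$, we conclude that
$$e(P)\ge\frac{\alpha d}{64pq^2}\ge\frac{\alpha^4d}{64\cdot9\cdot17^2\log^2d}\ge\frac{\alpha^4d}{2\cdot10^5\log^2d}.\qquad\square$$

## 7 Concluding remarks

Section 6.1 proves more than Theorem 1.2 states. In our ordering, every increasing *trail* is covered by $(8+o(1))n/\log n$ vertices. So the trails with $n-1$ edges guaranteed by [GK73] must pass through some vertex $\Omega(\log n)$ times.

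Both arguments are constructive. A tower with uniformly random bijections satisfies Lemma 4.1 with probability at least
$$1-\frac14\sum_{j\ge0}(32/e^4)^{2^j}>\frac12.$$
The proof of Lemma 5.4 is a deterministic polynomial-time algorithm, since each call computes a bounded number of height functions and makes at most two recursive calls.

The exact order of $f(n)$ remains open. Together with [BKP+20], Theorem 1.2 gives
$$\frac{n}{2^{O(\sqrt{\log n\log\log n})}}\le f(n)\le(16+o(1))\frac{n}{\log n}.$$
By Theorem 1.3, an upper bound of smaller order than $n/\log^2n$ would require orderings that cannot be scheduled in $O(n)$ rounds.
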